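\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Bad}{\mathcal{B}}
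\newcommand{\cc}{\mathsf{c}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\lip}{lip}

\begin{document}

\title{The metric measure boundary without noncollapsing assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the metric measure boundary of every $\RCD(K,N)$ space, with arbitrary reference measure. Let $n$ be the essential dimension and $\theta$ the density of the measure. The normalized deviation measures are bounded on unit balls by $C(K,N)\|\theta\|_\infty^2$. They converge to $\gamma_n\theta^2\haus^{n-1}$, restricted to the points where the space blows up to a half-space. This removes from the theorems of Bru\`e, Mondino and Semola the condition $\m=\haus^N$, the lower volume bound, and all hypotheses on the boundary.
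\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the first order term in the average volume of small balls under a lower Ricci bound, when collapse is allowed. Throughout, $(X,\dd,\m)$ is an $\RCD(-(N-1),N)$ space with $1<N<\infty$, with full support and more than one point. Other curvature bounds follow by scaling. The background that we need is listed at the end of this section.

Let $n\le N$ be the essential dimension of $X$ \cite{BS20}, and set
\[
\Theta_r(x):=\frac{\m(B_r(x))}{\omega_nr^n}\,,\qquad \theta(x):=\lim_{r\downarrow0}\Theta_r(x)\,.
\]
The limit exists in $(0,\infty)$ at $\m$-a.e.\ point, and it is the density of $\m$ with respect to $\haus^n$ on a set of full measure \cite{AHT18}. We consider
\begin{equation}\label{eq:mu}
\mu_r:=\frac1r\cV_r\,,\qquad \cV_r:=(\theta-\Theta_r)\,\m\,.
\end{equation}
If $\m=\haus^N$, then $n=N$ and $\theta=1$, so $\cV_r$ is the deviation measure of Kapovitch, Lytchak and Petrunin \cite{KLP21}. On a smooth weighted manifold with boundary, a direct computation gives $\mu_r\rightharpoonup\gamma_n\theta^2\haus^{n-1}\res\partial X$, where
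\[
\gamma_n:=\int_0^1\frac{\Leb^n(B_1(0)\cap\{x_n>t\})}{\omega_n}\di t=\frac{\omega_{n-1}}{(n+1)\,\omega_n}\,.
\]
Following \cite{KLP21}, the weak limit of $\mu_r$ as $r\downarrow0$, when it exists, is called the \emph{metric measure boundary}.

\begin{definition}
The \emph{reduced boundary} $\partial^*X$ is the set of points $x$ for which there is a number $\theta(x)\in(0,\infty)$ such that $(X,\dd/s,\m/s^n,x)$ converges to $(\R^n_+,|\cdot|,\theta(x)\Leb^n,0)$ in the pointed measured Gromov--Hausdorff sense as $s\downarrow0$.
\end{definition}

The set $\partial^*X$ is $\m$-negligible, and on it $\theta$ always denotes this number.

Alexandrov spaces have locally bounded $\mu_r$ by \cite{KLP21}. Bru\`e, Mondino and Semola \cite{BMS22} treated the case $\m=\haus^N$. They proved that if $\haus^N(B_1(p))\ge v$ and $B_2(p)$ does not meet the boundary, then $|\mu_r|(B_1(p))\le C(N,v)$ and $|\mu_r|(B_1(p))\to0$. For spaces with boundary they identified the limit under two further hypotheses: the double of $X$ is $\RCD$, and the distance from the boundary satisfies a Laplacian comparison. See \cite{Dou26} for a recent study of these conditions. Our results need none of these assumptions.

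\begin{theorem}\label{thm:bound}
Let $(X,\dd,\m)$ be an $\RCD(-(N-1),N)$ space. Then $\theta\in L^\infty_{\rm loc}(\m)$, and for every $p\in X$,
\begin{equation}\label{eq:main}
|\mu_r|(B_1(p))\le C(N)\,\|\theta\|^2_{L^\infty(B_2(p))}\qquad\text{for all }0<r\le1\,.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:limit}
Let $(X,\dd,\m)$ be an $\RCD(-(N-1),N)$ space. Then $\partial^*X$ is countably $\haus^{n-1}$-rectifiable, and both $\mu_r$ and $|\mu_r|$ converge weakly as $r\downarrow0$ to the Radon measure
\[
\gamma_n\,\theta^2\,\haus^{n-1}\res\partial^*X\,.
\]
In particular, the metric measure boundary vanishes on an open set if and only if that set meets $\partial^*X$ in an $\haus^{n-1}$-negligible set.
\end{theorem}

When $\m=\haus^N$, we have $\theta=1$ on $\partial^*X$, and $\partial^*X$ agrees with the usual boundary $\partial X$ up to an $\haus^{N-1}$-negligible set \cite{BNS22}. This gives the following.

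\begin{corollary}
On every $\RCD(-(N-1),N)$ space $(X,\dd,\haus^N)$ we have $|\mu_r|(B_1(p))\le C(N)$ for all $p\in X$ and $0<r\le1$, and $\mu_r\rightharpoonup\gamma_N\haus^{N-1}\res\partial X$.
\end{corollary}

The constant $\gamma(N)$ of \cite{BMS22} equals $\omega_{N-1}\gamma_N$, which is the limit mass of a unit boundary ball in the half-space.

\begin{remark}[Sharpness]
The square in \eqref{eq:main} is forced by homogeneity in $\m$. The order $r$ of $\cV_r$ cannot be improved uniformly, even without boundary: on the product of $\R^{n-1}$ with a circle of length $\eps$, one has $\mu_\eps(B_1(p))\ge c(n)>0$. Nor can the rate $o(r)$ in Theorem~\ref{thm:limit} be replaced by any fixed power $r^{1+\kappa}$. Indeed, for $0<a<1$ the space $([0,\infty),|\cdot|,x^a\di x)$ is $\RCD(0,2)$ and has empty reduced boundary, while $|\cV_r|([0,1])\ge c(a)r^{1+2a}$.
\end{remark}

On smooth manifolds the second order term of $\cV_r$ is the scalar curvature. Its integral has recently been bounded under noncollapsing in \cite{Xu26,HHL26}, and by \cite{HHL26} the best constant grows like $1/v$. Theorem~\ref{thm:bound} shows that no such loss occurs at first order.

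\subsection*{Outline of proof}
The argument of \cite{BMS22} rests on Reifenberg regularity and on the decomposition theorem of \cite{BNS22}, both of which require noncollapsing. We use four other ingredients:
\begin{itemize}
\item[(1)] a nondegeneracy estimate for distance coordinates, Theorem~\ref{thm:sep};
\item[(2)] a bound of order $\ell$ for the set of points that are singular at scale $\ell$, weighted by $\Theta_\ell$, Theorem~\ref{thm:sing};
\item[(3)] an $\eps$-regularity theorem with the superlinear rate $r^{5/4}$, Theorem~\ref{thm:reg};
\item[(4)] a description of $X$ in codimension one, Proposition~\ref{prop:rank}.
\end{itemize}
The first three give Theorem~\ref{thm:bound}. The fourth is needed to identify the limit.

\subsubsection*{Distance coordinates}
The use of distance functions for this problem goes back to \cite{KLP21}. We show that on a ball $B_\ell(x)$ they span $n$ directions, with slope at least a multiple of $\Theta_\ell(x)$. The proof compares the integral maximum principle \cite{Gr94} with a lower heat kernel bound that has the exact Gaussian factor. That bound comes from the dynamical form of the entropic cost, see \cite{GT20}. We also use the relation between Fisher information and Nash entropy from \cite{Bam20,Ge26}. Ren \cite{Ren26} proved by another entropy argument that $\log\theta\in L^2_{\rm loc}$.

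\subsubsection*{Singular and regular balls}
On a singular ball, the distance functions cannot be almost affine relative to their least slope. We bound this failure along geodesics, by an integrated version of the Hessian estimate of Colding and Naber \cite{CN12,De20}. On regular balls, the first order error in harmonic coordinates is odd and does not contribute to the volume. This is a quantitative counterpart of the second order correction in \cite{BMS22}, and we combine it with the transformation idea of \cite{CJN21}. The weighted maximal function used in (4) is that of \cite{BNS22,BMS22}.

\subsection*{Conventions and background}
Unless stated otherwise, $C$, $c$ and the constants in $\lesssim$, $\simeq$ depend only on $N$. We write $\dd_p=\dd(p,\cdot)$, and $N_r(A)$ for the open $r$-neighbourhood of $A$. The rescaled space is $X_{x,s}=(X,\dd/s,\m/\m(B_s(x)),x)$. For a map $u$ we put $G_u=(\ip{\nabla u_a}{\nabla u_b})_{ab}$ and $J_u=\det G_u$. The heat semigroup is $P_t$ and its kernel is $H_t$.

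We freely use the Bishop--Gromov inequality for balls and spheres, measure contraction, Laplacian comparison, the Poincar\'e and segment inequalities, cut-off functions with bounded Laplacian \cite{MN19}, and interior Lipschitz bounds for functions with bounded Laplacian \cite{J14}. We also use the following facts.
\begin{itemize}
\item[(F1)] The kernel $H_t$ satisfies two-sided Gaussian bounds, and $\nabla H_t$, $\partial_tH_t$ satisfy Gaussian upper bounds \cite{JLZ16}. For positive solutions and $0<t<t'\le3$, the Harnack inequality \cite{J15} reads
\[
u(t,x)\lesssim (t'/t)^{N/2}\exp\Big(\frac{(1+Ct')\dd(x,y)^2}{4(t'-t)}\Big)u(t',y)\,.
\]
\item[(F2)] Bochner's inequality holds with the Hessian term \cite{Sa14,G18}. With $\kappa_t=e^{2(N-1)t}$ and $t\le1$, it gives $\lip(P_tf)^2\le\kappa_tP_t|\nabla f|^2$ everywhere. Almost everywhere it gives $|\nabla P_tf|^2\le(\frac1{2t}+C)P_t(f^2)$ and
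\begin{equation}\label{eq:BE}
\kappa_tP_t|\nabla f|^2-|\nabla P_tf|^2\ge2\int_0^tP_{t-\tau}|\Hess P_\tau f|^2\di\tau\,.
\end{equation}
\item[(F3)] The tangent module has dimension $n$ \cite{BS20}. The essential dimension is lower semicontinuous under convergence \cite{K19}. A noncompact $\RCD(0,N)$ space of essential dimension one is either a line with constant density, or a half-line with nondecreasing density $h$ such that $h^{1/(N-1)}$ is concave \cite{KL16}.
\item[(F4)] Sobolev calculus and resolvents are stable under measured Gromov--Hausdorff convergence, and harmonic functions on the limit can be approximated by harmonic functions \cite{AH17,AH18}. On an $\RCD(0,N)$ space, a harmonic map to $\R^k$ with $G_u=I$ is the projection of a splitting $\R^k\times Z$, and any line splits off \cite{G13,ABS19}.
\item[(F5)] Let $f$ be Lipschitz and in the domain of $\Delta$. For $\m\otimes\m$-a.e.\ $(x,y)$, the geodesic $\gamma:[0,1]\to X$ from $x$ to $y$ satisfies $(f\circ\gamma)'=\ip{\nabla f}{\gamma'}$ with $\gamma'=\dd(x,y)\nabla\dd_x$. Moreover $(f\circ\gamma)'$ is locally absolutely continuous, and $|(f\circ\gamma)''|\le\dd(x,y)^2|\Hess f|\circ\gamma$ \cite{GT21,De20}.
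\end{itemize}

\section{Metric measure boundary and singular balls}

In this section we state ingredients (1)--(3) and deduce Theorem~\ref{thm:bound} from them. Their proofs occupy Sections~\ref{sec:sep}--\ref{sec:reg}.

Fix a distance inducing pointed measured Gromov--Hausdorff convergence on the compact class of normalized $\RCD(-(N-1),N)$ spaces. For $s\le1$, call $(x,s)$ \emph{$\delta$-regular} if $X_{x,s}$ is at distance less than $\delta$ from $\R^n$. Let $\Bad_{\delta,s}$ be the closed set of points $x$ for which this fails.

\begin{definition}
Let $B=B_R(o)$, let $\nu=\m\res B/\m(B)$, and let $1\le j\le N$ be an integer. The ball $B$ is \emph{$(j,L)$-separating} if, for all $t>0$ and all Borel sets $A,Y\subset B$ with $\nu(Y)\ge1/2$,
\[
\fint_A\fint_Y\big(\dd(x,p)-\dd(A,p)\big)\di\nu(p)\di\m(x)\le t\quad\Longrightarrow\quad\m(A)\le Lt^j\,.
\]
\end{definition}

Taking $A$ to be a ball, we see that this implies
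\begin{equation}\label{eq:ahl}
\m(B_t(x))\le2^jLt^j\qquad\text{whenever }B_t(x)\subset B\,.
\end{equation}

\begin{theorem}[Distance coordinates]\label{thm:sep}
\begin{itemize}
\item[(i)] Let $R\le1$. Suppose that $\m(B_r(y))\le Mr^j$ for all $r\le R$ and all $y\in B_{2R}(o)$ outside a set of measure $c(N)\m(B_R(o))$. Then $B_R(o)$ is $(j,L)$-separating, with $L=CM^2R^j/\m(B_R(o))$.
\item[(ii)] We have $\theta\in L^\infty_{\rm loc}$, and $\Theta_r(x)\lesssim\|\theta\|_{L^\infty(B_r(x))}$ for all $x\in X$ and $r\le1$.
\end{itemize}
\end{theorem}

\begin{theorem}[Singular balls]\label{thm:sing}
Let $B_R(o)$ be $(n,L)$-separating. Let $s\le1$, $B_{2s}(z)\subset B_R(o)$ and $\nu(B_{10s}(z))\le1/4$. Then, for all $\delta>0$ and $\ell\le s$,
\[
\int_{B_s(z)\cap\Bad_{\delta,\ell}}\Theta_\ell\di\m\le C(N,\delta)\,L\,\ell\,\frac{\m(B_s(z))}s\,.
\]
\end{theorem}

\begin{theorem}[$\eps$-regularity]\label{thm:reg}
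The following holds for $\delta\le\delta(N)$. Let $r\le\ell\le1$, and let $F\subset B_\ell(z)$ be a Borel set such that $(x,2^ir)$ is $\delta$-regular whenever $x\in F$, $i\ge0$ and $2^ir<\ell$. Then
\[
\int_F|\Theta_r-\Theta_{r/2}|\di\m\lesssim(r/\ell)^{5/4}\,\Theta_\ell(z)\,\m(B_\ell(z))\,.
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:bound}}
Fix $\delta$ as in Theorem~\ref{thm:reg}. Let $r\le s\le1$ and let $E\subset B_s(z)$ be Borel. Almost everywhere, $|\theta-\Theta_r|\le\sum_\rho|\Theta_\rho-\Theta_{\rho/2}|$, where $\rho$ ranges over $2^{-a}r$, $a\ge0$.

For each $\rho$, group the points of $E$ by the first scale $\ell=2^b\rho<s$, $b\ge0$, at which they are not $\delta$-regular. Cover each group by balls of radius $\ell$ that are centred in it and have bounded overlap. The points having no such scale are covered by $B_s(z)$. Theorem~\ref{thm:reg} gives
\begin{equation}\label{eq:sum}
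|\cV_r|(E)\lesssim\sum_\rho\sum_\ell\Big(\frac\rho\ell\Big)^{5/4}\int_{N_\ell(E\cap\Bad_{\delta,\ell})}\Theta_\ell\di\m+\Big(\frac rs\Big)^{5/4}\Theta_s(z)\,\m(B_s(z))\,.
\end{equation}

Let $R=\frac1{10}\min\{1,\operatorname{diam}X\}$, $z\in B_1(p)$ and $M=\|\theta\|_{L^\infty(B_2(p))}$. By Theorem~\ref{thm:sep}, the ball $B_R(z)$ is $(n,L)$-separating with $L=CM^2R^n/\m(B_R(z))$, and $M\lesssim L$. Since $X$ is geodesic and doubling, $\nu(B_{20s}(z))\le1/4$ for $s\le cR$.

We have $N_\ell(\Bad_{\delta,\ell})\subset\Bad_{\delta',\ell}$ for some $\delta'=\delta'(N,\delta)$. So we can apply Theorem~\ref{thm:sing} on $B_{2s}(z)$ to each term of \eqref{eq:sum}. Since $\sum_\rho\sum_\ell\rho^{5/4}\ell^{-1/4}\lesssim r$, we get
\begin{equation}\label{eq:local}
|\mu_r|\big(B_s(z)\cap B_1(p)\big)\lesssim L\,\frac{\m(B_s(z))}s\qquad\text{for }s\le cR
\end{equation}
and $r\le s$. For $s<r\le1$, the same bound follows from $\theta,\Theta_r\lesssim M$.

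When $s=cR$, the right hand side of \eqref{eq:local} is at most $CM^2$. As $B_1(p)$ is covered by $C(N)$ such balls, \eqref{eq:main} follows. \qed

\section{Distance coordinates via the heat kernel}\label{sec:sep}

We first prove Theorem~\ref{thm:sep}, and then turn separation into a statement of linear independence.

\begin{lemma}\label{lem:heat}
Let $t\le1$ and $d=\dd(x,y)\le2$, and let $\gamma:[0,1]\to X$ be a geodesic from $x$ to $y$. Then
\[
H_{3t}(x,y)\gtrsim\frac{e^{-d^2/12t}}{\sqrt{\m(B_{\sqrt t}(\gamma_{1/3}))\,\m(B_{\sqrt t}(\gamma_{2/3}))}}\,.
\]
\end{lemma}

\begin{proof}
For $\tau\in[0,t]$, let $z_\tau$ run along $\gamma$ from $\gamma_{1/3}$ to $\gamma_{2/3}$ at speed $d/3t$. Put $\rho_\tau=H_t(z_\tau,\cdot)$, $a=(1+Ct)\dd_x^2/4t$ and $b=(1+Ct)\dd_y^2/4t$. Two applications of the Harnack inequality give
\[
H_t(x',y')\lesssim H_{3t}(x,y)e^{a(x')+b(y')}\,.
\]
Thus $u_\tau=P_\tau(\rho_0e^{-a})$ satisfies $u_t\lesssim H_{3t}(x,y)e^b$. By Laplacian comparison, both $\int a\rho_0$ and $\int b\rho_t$ are at most $d^2/36t+C$.

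Set $g_\tau=\log u_\tau-\frac12\log\rho_\tau$ and $\Phi(\tau)=\int g_\tau\rho_\tau\di\m$. To differentiate $\Phi$, we use $u+\eps$ in place of $u$ and let $\eps\downarrow0$ at the end; (F1) controls the tails. The variation of $u$ contributes
\[
\int\frac{\Delta u}u\,\rho=\int\Big(|\nabla g|^2-\frac14|\nabla\log\rho|^2\Big)\rho\,.
\]
Since $\int\rho_\tau=1$, the variation of $\rho$ contributes the derivative of $P_tg$ along $z_\tau$, with $g$ frozen. By (F2), this is at least $-\kappa_t^{1/2}(d/3t)(\int|\nabla g|^2\rho)^{1/2}$. As $\int|\nabla\log\rho|^2\rho\lesssim1/t$, we obtain $\Phi'\ge-\kappa_td^2/36t^2-C/t$. Integration yields
\[
\log H_{3t}(x,y)\ge\frac12\int\rho_0\log\rho_0+\frac12\int\rho_t\log\rho_t-\frac{d^2}{12t}-C\,.
\]
The Gaussian bounds give $\int\rho_\tau\log\rho_\tau=-\log\m(B_{\sqrt t}(z_\tau))+O(1)$, which concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sep}}
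(i) Rescale to $R=1$, and let $A,Y,t$ be as in the definition of separation. Since $\m(B)\lesssim M$, we may assume $t\le1$.

At least half of the pairs $(x,p)\in A\times Y$ satisfy $\dd(x,p)\le\dd(A,p)+2t$. Fix $x$. By measure contraction, if $c(N)$ is small, then for all $p$ outside a set of $\nu$-measure $1/8$, the two trisection points of a geodesic from $x$ to $p$ satisfy the assumed volume bound. So Lemma~\ref{lem:heat} gives
\[
H_t(x,p)\gtrsim M^{-1}t^{-j/2}e^{-\dd(A,p)^2/4t}
\]
on at least one eighth of $A\times B$.

The integral maximum principle states that $\int(P_t1_A)^2e^{\dd(A,\cdot)^2/2t}\di\m\le\m(A)$. Therefore
\[
\frac{\m(A)\m(B)}{Mt^{j/2}}\lesssim\int_BP_t1_A\,e^{\dd(A,\cdot)^2/4t}\di\m\le\sqrt{\m(A)\m(B)}\,,
\]
which is the claim.

(ii) Since $\sup_{r\le1}\Theta_r<\infty$ almost everywhere, (i) applies to every unit ball with $j=n$ and some finite $M$. By \eqref{eq:ahl}, the functions $\Theta_r$, $r\le1$, are locally uniformly bounded. Hence so is $\theta$.

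Let $\mathsf S_t(y)=-\int H_t\log H_t(y,\cdot)\di\m$, which equals $\log\m(B_{\sqrt t}(y))+O(1)$. Let $\rho$ be a Lipschitz probability density supported in $B_r(x)$, with $\int|\nabla\rho|\lesssim1/r$. The heat equation in $y$ gives
\[
\frac{\di}{\di t}\int\mathsf S_t\rho=\iint\frac{|\nabla_yH_t|^2}{H_t}\rho(y)+\iint(1+\log H_t)\ip{\nabla_yH_t}{\nabla\rho(y)}\,.
\]
Fix a unit vector $e$ at $y$. The reverse Poincar\'e inequality in (F2) gives, by duality, $\int\ip e{\nabla_yH_t}^2/H_t\le\frac1{2t}+C$. By (F3), the first term is thus at most $\frac n{2t}+C$.

In the second term we may add $\log\m(B_{\sqrt t}(y))$ to $\log H_t$, because $\int\nabla_yH_t(y,\cdot)=0$. By (F1), this term is then $O(1/(r\sqrt t))$. Integrating from $t$ to $r^2$, we find
\[
\log\Theta_r(x)\le\int\rho\log\Theta_{\sqrt t}\di\m+C\,.
\]
We let $t\downarrow0$ and apply Fatou's lemma, using the local upper bound on $\Theta_{\sqrt t}$. \qed

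\subsection{Independent distance functions}
\begin{lemma}\label{lem:pivot}
There is $\kappa=\kappa(N)>0$ with the following property. Let $B_R(o)$ be $(j,L)$-separating, let $B=B_\ell(x)\subset B_R(o)$, and set $\lambda=\m(B)/(L\ell^j)$. Suppose that $\nu(Y)\ge1/2$, and that for each $p\in Y$ we are given an $e^N$-Lipschitz function $\psi_p\le\dd_p$ on $B$ with $\fint_B(\dd_p-\psi_p)\le\kappa\lambda\ell$. Then there are $p_1,\dots,p_j\in Y$ such that
\[
\osc_B\sum_ia_i\psi_{p_i}\gtrsim\lambda\ell|a|\qquad\text{for all }a\in\R^j\,.
\]
\end{lemma}

\begin{proof}
We apply Gaussian elimination to the kernel $K_0(y,p)=\psi_p(y)-\psi_p(x)$ on $B\times Y$. Choose $(y_i,p_i)$ such that $\pi_i=K_{i-1}(y_i,p_i)$ satisfies $|\pi_i|\ge\frac12\sup|K_{i-1}|$. Put
\[
u_i=K_{i-1}(\cdot,p_i)/\pi_i\,,\qquad w_i=K_{i-1}(y_i,\cdot)/\pi_i\,,\qquad K_i=K_{i-1}-\pi_iu_i\otimes w_i\,.
\]
Then $|u_i|,|w_i|\le2$ and $|\pi_i|\lesssim\ell$.

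Suppose that $\sup|K_k|\le\kappa\lambda\ell$ for some $k<j$. By \eqref{eq:ahl}, we may assume $\kappa\lambda\le1$. Partition $B$ into at most $(5/\kappa\lambda)^{j-1}$ sets $A$ on which $u_1,\dots,u_k$ oscillate by at most $\kappa\lambda$. On each $A$, every $\psi_p$ oscillates by at most $C\kappa\lambda\ell$. Hence
\[
\dd(y,p)-\dd(A,p)\le(\dd_p-\psi_p)(y)+C\kappa\lambda\ell\qquad\text{for }y\in A\,.
\]
By Markov's inequality, the sets $A$ to which separation applies with $t=C\kappa\lambda\ell$ fill half of $B$. So $\m(B)\lesssim(\kappa\lambda)^{1-j}L(\kappa\lambda\ell)^j=\kappa\,\m(B)$, which is absurd for small $\kappa$.

Thus $|\pi_i|\ge\kappa\lambda\ell/2$ for all $i\le j$. The matrix $(K_0(y_a,p_b))_{ab}$ is the product of $\operatorname{diag}(\pi_i)$ with two bounded unipotent triangular matrices, one on each side. Its inverse therefore has norm at most $C/\lambda\ell$.
\end{proof}

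\section{Control of singular balls}\label{sec:sing}

Here we prove Theorem~\ref{thm:sing}. For $p\in X$, let $f_p$ be equal to $\dd_p$ where $\dd_p\ge1$, and to $(1+\dd_p^2)/2$ elsewhere. By Laplacian comparison, for a suitable $C_0(N)$ the measure $\sigma_p:=C_0\m-\Delta f_p$ satisfies
\begin{equation}\label{eq:sigma}
\sigma_p\ge\m\,,\qquad|\Delta f_p|\lesssim\sigma_p\,,\qquad\sigma_p(B_r(x))\lesssim\m(B_r(x))/r\quad\text{for }r\le1\,.
\end{equation}
The last bound is obtained by testing with a Lipschitz cut-off. For $t\le1$, set
\[
E_p:=\fint_0^tP_{t-\tau}|\Hess P_\tau f_p|^2\di\tau\,.
\]

\begin{lemma}\label{lem:needle}
Let $\dd(p,z)\ge10$, and let $\Lambda(x)$ be any positive constant multiple of $1/H_{2t}(x,x)$. Then
\[
\int_{B_1(z)}\Big(\min\{\Lambda,E_p/\Lambda\}+P_t\sigma_p\Big)\di\m\lesssim\m(B_1(z))\,.
\]
\end{lemma}

\begin{proof}
Write $f=f_p$, $\sigma=\sigma_p$, and $y=C_0+(f-P_tf)/t=\fint_0^tP_\tau\sigma\di\tau\ge1$. By \eqref{eq:sigma} and (F1),
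\begin{equation}\label{eq:y}
\int_{B_4(z)}(y+P_t\sigma)\di\m\lesssim\m(B_1(z))\,.
\end{equation}

We disintegrate $\m$ along the maximal geodesics issuing from $p$, as in \cite{CM20}. On a geodesic parametrized by arclength $\tau\in(0,b)$, the conditional density $h$ satisfies
\[
-C\Big(1+\frac1{b-\tau}\Big)\le(\log h)'\le C\Big(1+\frac1\tau\Big)\,.
\]
Consider a geodesic meeting $B_1(z)$. Let $D=\dd(p,z)$ and $I=(D-2,\min\{b,D+2\})$, and let $\varrho$ be the distance to the right endpoint of $I$. The corresponding segment has length at least $1$ and lies in $B_4(z)$. The bounds on $h$ give
\begin{equation}\label{eq:h}
\varrho|h'|\lesssim h\,,\qquad\sup_Ih+\int_I|h'|\lesssim\int_Ih\,.
\end{equation}
Primes denote derivatives along this segment. Put $\alpha=(P_tf)'$ and $q=(\kappa_t+1-2\alpha)/2t$.

\textbf{Step 1: the Hessian.} We have $0\le\kappa_t-\alpha^2\le2tq$, so \eqref{eq:BE} gives $E_p\le q$ almost everywhere. Also $q\le y'+C$. Integrate $\varrho hy'$ by parts. The boundary terms are nonpositive, so \eqref{eq:h} yields
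\begin{equation}\label{eq:q}
\int_I\varrho\,q\,h\lesssim\int_Iy\,h\,.
\end{equation}

\textbf{Step 2: the weight.} We claim that
\begin{equation}\label{eq:weight}
|(\log\Lambda)'|\lesssim\sqrt q+P_t\sigma\,.
\end{equation}
Let $a(x)=H_{2t}(x,x)=\|H_t(x,\cdot)\|_2^2$. Fix a point $x$ of the segment where $a'$ and $\alpha$ exist, and let $g=H_t(x,\cdot)$. Then $a'=2\beta$ at $x$, where $\beta=(P_tg)'$. By (F2), for every real $\lambda$,
\[
2(\alpha+\lambda\beta)-1\le(\alpha+\lambda\beta)^2\le\kappa_t\big(1+2\lambda P_t\ip{\nabla f}{\nabla g}+\lambda^2P_t|\nabla g|^2\big)\,.
\]
Optimizing in $\lambda$ gives $|\beta-\kappa_tP_t\ip{\nabla f}{\nabla g}|\lesssim(tq\,P_t|\nabla g|^2)^{1/2}$. At $x$, (F1) gives $g\lesssim a$ and $P_t|\nabla g|^2\lesssim a^2/t$. Moreover
\[
|P_t\ip{\nabla f}{\nabla g}|=\frac12\Big|\int g^2\di\Delta f\Big|\lesssim a\,P_t\sigma\,.
\]
This proves \eqref{eq:weight}.

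\textbf{Step 3: conclusion.} Put $w=\Lambda\varrho$. Where $w\ge1$, we have $E_p/\Lambda\le\varrho q$. Where $w<1$, we use \eqref{eq:weight} and $w^2/\Lambda\le\varrho$ to get
\[
\Lambda=-w'+w(\log\Lambda)'\le-w'+\frac\Lambda2+C\varrho q+CP_t\sigma\,.
\]
Hence
\[
\min\{\Lambda,E_p/\Lambda\}\le-2(\min\{w,1\})'+C\varrho q+CP_t\sigma\,.
\]
Integrate against $h$. By \eqref{eq:h} and \eqref{eq:q}, the result is at most $C\int_I(y+P_t\sigma)h$. It remains to integrate over the geodesics and apply \eqref{eq:y}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sing}}
Replacing $(\dd,\m)$ by $(\dd/s,\m/s^n)$, we may assume $s=1$. Put $t=\ell^2$ and
\[
\Lambda(x)=\frac1{L\ell^{n+1}H_{2t}(x,x)}\simeq\frac{\Theta_\ell(x)}{L\ell}\,.
\]
We claim that there is $\eps=\eps(N,\delta)>0$ such that, for $x\in B_1(z)$, the pair $(x,\ell)$ is $\delta$-regular whenever the set
\[
Y=\{p:\dd(p,z)\ge10,\ E_p(x)\le\eps^2\Lambda(x)^2,\ P_t\sigma_p(x)\le\eps\Lambda(x)\}
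\]
has $\nu(Y)\ge1/2$.

The claim implies the theorem. Indeed, at each $x\in B_1(z)\cap\Bad_{\delta,\ell}$ we then have
\[
\Lambda\le\eps^{-2}\min\{\Lambda,E_p/\Lambda\}+\eps^{-1}P_t\sigma_p
\]
for a set of $p\notin B_{10}(z)$ of $\nu$-measure at least $1/4$. We integrate in $p$ and $x$, and apply Lemma~\ref{lem:needle}.

To prove the claim, let $\lambda=\m(B_\ell(x))/(L\ell^n)\simeq\ell\Lambda(x)$. Since $\lambda\lesssim1$ and $P_t\sigma_p\ge1$, we have $\ell\lesssim\eps$. For $p\in Y$, set
\[
\psi_p=\fint_{t/4}^{t/2}(P_\tau f_p-C_0\tau)\di\tau=f_p-\fint_{t/4}^{t/2}\int_0^\tau P_{\tau'}\sigma_p\di\tau'\di\tau\le f_p\,.
\]
The Gaussian lower bound and the Harnack inequality give
\[
\fint_{B_\ell(x)}(\dd_p-\psi_p)\lesssim\fint_{t/4}^{t/2}\int_0^\tau P_{\tau'+t/4}\sigma_p(x)\di\tau'\di\tau\lesssim tP_t\sigma_p(x)\lesssim\eps\lambda\ell\,.
\]
For each fixed $T$, they also give
\[
\ell^2\fint_{B_{T\ell}(x)}|\Hess\psi_p|^2\le C(N,T)\eps^2\lambda^2\,,\qquad\ell\sup_{B_{T\ell}(x)}|\Delta\psi_p|\le C(N,T)\eps\lambda\,.
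\]

For small $\eps$, Lemma~\ref{lem:pivot} provides $n$ points $p_i\in Y$. Choose an Auerbach basis of the span of the functions $\psi_{p_i}-\psi_{p_i}(x)$, for the norm $\ell^{-1}\osc_{B_\ell(x)}$. Its coefficients are at most $C/\lambda$. After rescaling to $X_{x,\ell}$, we have functions $v_1,\dots,v_n$ that vanish at $x$ and satisfy
\[
\osc_{B_1}\sum_ia_iv_i\simeq|a|\,,\qquad\sup_{B_T}|\Delta v_i|+\Big(\fint_{B_T}|\Hess v_i|^2\Big)^{1/2}\le C(N,T)\eps\,.
\]
Caccioppoli's inequality bounds $|\nabla v_i|$ in $L^2(B_{1/2})$. The Poincar\'e inequality for $|\nabla v_i|$ extends this bound to every $B_T$. So the $v_i$ are locally uniformly Lipschitz.

Along any sequence of such configurations with $\eps\to0$, a subsequence converges to an $\RCD(0,N)$ space. The $v_i$ converge to $n$ linearly independent harmonic functions that vanish at the base point and have constant Gram matrix. By (F4) the limit splits off $\R^n$, and by (F3) it equals $\R^n$. This proves the claim. \qed

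\section{Second order cancellation on regular balls}\label{sec:reg}

We now prove Theorem~\ref{thm:reg}. We start with an estimate at a single scale, in which the affine part of the metric makes no contribution at first order.

\begin{lemma}\label{lem:cancel}
Let $(z,1)$ be $\delta(N)$-regular. Let $u:B_{200}(z)\to\R^n$ be harmonic with $\fint_{B_{100}(z)}G_u=I$, and let $A$ be an affine map from $\R^n$ to the symmetric matrices. If $e>0$ satisfies
\[
\fint_{B_{200}(z)}|\Hess u|^2+\fint_{B_{100}(z)}|G_u-A(u)|\le e\,,
\]
then $\fint_{B_1(z)}|\Theta_1/\Theta_{1/2}-1|\di\m\lesssim e^{2/3}$.
\end{lemma}

\begin{proof}
By doubling, we may assume that $e$ is small. Normalize $\m(B_1(z))=1$ and $u(z)=0$. The Poincar\'e inequality and the gradient estimate give $|\nabla u|\lesssim1$ on $B_{100}(z)$, and $\fint_{B_{100}(z)}|G_u-I|^2\lesssim e$. By compactness, $u$ is as close as we wish to a measure preserving isometry on $B_{50}(z)$, up to the normalization of $\Leb^n$. It follows that the coefficients of $A-I$ are $O(\sqrt e)$. The function
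\[
W=e+|\Hess u|^2+|G_u-I|^2+|G_u-A(u)|
\]
has integral $O(e)$ on $B_{100}(z)$.

For $x\in B_1(z)$, use the coordinates $\xi=A(u(x))^{-1/2}(u-u(x))$. Their Gram matrix $G$ satisfies
\[
G=I+\Gamma\xi+O(W)\,,\qquad|G-I|^2\lesssim W\,,
\]
where $\Gamma$ is linear and $|\Gamma|\lesssim\sqrt e$.

\textbf{Step 1: the distance.} Let $\gamma$ join $x$ to $y\in B_{20}(z)$ as in (F5), and put $c=\xi\circ\gamma$. Then $c'=\xi(y)+\omega$, where $\int_0^1\omega=0$ and $\sup|\omega|^2\lesssim\int_0^1W\circ\gamma$.

By (F3), the differential $D$ of $\xi$ is a square matrix, and $G=DD^*$. Hence
\[
\dd(x,y)^2-\ip{(2I-G)c'}{c'}=|(I-D^*D)\gamma'|^2=O(W\circ\gamma)\,.
\]
We integrate this over $[0,1]$, using $c(\tau)=\tau\xi(y)+O(\sup|\omega|)$, and obtain
\begin{equation}\label{eq:dist}
\dd(x,y)^2=|\xi(y)|^2-Q(\xi(y))+O\Big(\int_0^1W\circ\gamma\Big)\,,\qquad Q(\xi)=\tfrac12\ip{(\Gamma\xi)\xi}\xi\,.
\end{equation}
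Let $e(x)$ be the integral of $\int_0^1W\circ\gamma$ over $y\in B_{20}(z)$. Then $e(x)\ge e$, and the segment inequality gives $\int_{B_1(z)}e(x)\di\m\lesssim e$.

\textbf{Step 2: the measure.} Let $\mathfrak n=\xi_\#(\m\res B_{20}(z))$. All test functions and vector fields in this step are supported in $\{|\xi|\le4\}$. Testing $\Delta\xi_a=0$ with $\Phi_a\circ\xi$ gives
\begin{equation}\label{eq:div}
\int\diver\Phi\di\mathfrak n=-\sum_{a,b}\int\partial_b\Phi_a\,(\Gamma\xi)_{ab}\di\mathfrak n+O(e\|\nabla\Phi\|_\infty)\,.
\end{equation}
Fix a smooth even function $f_0$ with $\int f_0\di\xi=1$, and put $\vartheta=\int f_0\di\mathfrak n$. By Bogovski\u\i's construction \cite{CoM10}, any $f\in C^{1/2}$ can be written as $f_0\int f+\diver\Phi$, with $\|\Phi\|_{C^{1,1/2}}\lesssim\|f\|_{C^{1/2}}$. So \eqref{eq:div} first gives
\[
\int f\di\mathfrak n=\vartheta\int f\di\xi+O(\sqrt e\,\|f\|_{C^{1/2}})\,.
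\]
Apply this to the integral on the right of \eqref{eq:div}, and integrate by parts twice. With the constant vector $\beta_a=\sum_b\partial_b(\Gamma\xi)_{ab}$, we obtain
\begin{equation}\label{eq:meas}
\int f\di\mathfrak n=\vartheta\int f(\xi)(1-\beta\cdot\xi)\di\xi+O(e\|f\|_{C^{1/2}})\,.
\end{equation}

\textbf{Step 3: the volume.} For $\rho\in[1/4,2]$, the set $\{|\xi|\le3:|\xi|^2-Q(\xi)<\rho^2\}$ is a radial graph. Its radius is $\rho$, plus an odd term of size $O(\sqrt e)$, plus $O(e)$. So the integral of $1-\beta\cdot\xi$ over it equals $\omega_n\rho^n+O(e)$.

Put $V(\rho)=\m(B_\rho(x))-\vartheta\omega_n\rho^n$ and $\eps=e^{1/3}$. Averaging $1_{\{\dd_x<\rho\}}$ over an interval $J\subset[1/4,2]$ of length $\eps$ or $2\eps$ produces a $C/\eps$-Lipschitz function of $\dd_x^2$. Therefore \eqref{eq:dist} and \eqref{eq:meas} give
\[
\Big|\fint_JV\Big|\lesssim\frac{e(x)}\eps\,.
\]
The Bishop--Gromov inequality for spheres gives $V''\le C$. Thus, for $\rho\in\{1/2,1\}$ and $0\le a\le\eps$,
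\[
\tfrac12\big(V(\rho-a)+V(\rho+a)\big)-C\eps^2\le V(\rho)\le2V(\rho+a)-V(\rho+2a)+C\eps^2\,.
\]
Averaging in $a$, we find $|V(\rho)|\lesssim\eps^2+e(x)/\eps$. Hence $|\Theta_1(x)-\Theta_{1/2}(x)|\lesssim\eps^2+e(x)/\eps$, and we integrate in $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}
Rescale so that $\ell=1$ and $\m(B_1(z))=1$. We may assume that $r$ is small and that $F\ne\emptyset$. For small $\delta$ there is then a harmonic map $u:B_{1000}(z)\to\R^n$ such that $G=G_u$ is close to $I$ in $L^2$, with $|\nabla u|$ and $\int|\Hess u|^2$ bounded on $B_{900}(z)$. Put $\eta=1/50$.

\textbf{Step 1: slow degeneration.} For $x\in F$ and $v=a\cdot u\neq0$, let $\mathcal I(s)=\fint_{B_s(x)}|\nabla v|^2$. We claim that, at the scales $s=100\cdot2^ir$ with $r\le2^ir<1$,
\[
\mathcal I(2s)\le2^\eta\mathcal I(s)\quad\Longrightarrow\quad\mathcal I(s)\le2^\eta\mathcal I(s/2)\,.
\]
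Otherwise, letting $\delta\to0$ gives a harmonic function on $B_2\subset\R^n$ with $\mathcal I(1)=1$, $\mathcal I(2)\le2^\eta$ and $\mathcal I(1/2)\le2^{-\eta}$. In $\R^n$ we have $\mathcal I(s)=\sum_kc_ks^{2k}$ with $c_k\ge0$. Equality in the Cauchy--Schwarz inequality then forces $\eta$ to be an even integer, a contradiction.

The premise holds at the largest scale. Consequently
\[
\bar G_x:=\fint_{B_{100r}(x)}G\gtrsim r^\eta I\,.
\]
Comparing volumes at consecutive regular scales also gives $\Theta_r(x)\lesssim r^{-\eta}\Theta_1(z)$.

\textbf{Step 2: smoothing the Gram matrix.} Let $\chi$ be a cut-off equal to $1$ on $B_{10}(z)$ and supported in $B_{20}(z)$. By Bochner's inequality and polarization, $\Delta(\chi G)$ is a measure of bounded mass. The local Bochner inequality and (F1) give $\|\Hess P_tg\|_{L^1}\lesssim\|g\|_{L^1}/t$ for $t\le1$. Hence
\[
f:=P_{r^2}(\chi G)=P_1(\chi G)-\int_{r^2}^1P_t\Delta(\chi G)\di t
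\]
satisfies
\begin{equation}\label{eq:f}
\|f-\chi G\|_{L^1}\lesssim r^2\,,\qquad\|\nabla f\|_{L^2}\lesssim1\,,\qquad\|\Hess f\|_{L^1}\lesssim\log(1/r)\,.
\end{equation}

\textbf{Step 3: affine approximation.} Consider a harmonic map $\tilde u$ at unit scale, normalized as in Lemma~\ref{lem:cancel}, and with small Hessian. Given a function $g$ in the domain of $\Delta$, put $v=g-a\cdot\tilde u$, where $a=\fint\ip{\nabla g}{\nabla\tilde u}$. All averages here are over $B_{100}$. Then $\ip{\nabla v}{\nabla\tilde u}$ has mean zero. By (F3),
\[
|\nabla v|\lesssim|\ip{\nabla v}{\nabla\tilde u}|+|G_{\tilde u}-I|\,|\nabla v|\,.
\]
Applying the Poincar\'e inequality first to $\ip{\nabla v}{\nabla\tilde u}$ and then to $v$, we get
\[
\fint\Big|v-\fint v\Big|\lesssim\fint\big(|\Hess g|+|\nabla g|^2+|\Hess\tilde u|^2\big)\,.
\]

We use this on $X_{x,r}$, with $\tilde u=\bar G_x^{-1/2}u/r$, for the entries of $\bar G_x^{-1/2}f\bar G_x^{-1/2}$. Lemma~\ref{lem:cancel} then shows that
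\[
\fint_{B_r(x)}\Big|\frac{\Theta_r}{\Theta_{r/2}}-1\Big|\lesssim\Big(r^{-2\eta}\fint_{B_{200r}(x)}\big(r^2(|\Hess u|^2+|\nabla f|^2+|\Hess f|)+|G-f|\big)\Big)^{2/3}.
\]
If the Hessian of $\tilde u$ is not small, this inequality holds by doubling.

Finally, sum over a cover of $F$ by balls $B_r(x)$, $x\in F$, with bounded overlap. By Step~1, H\"older's inequality and \eqref{eq:f},
\[
\int_F|\Theta_r-\Theta_{r/2}|\lesssim\Theta_1(z)\,r^{-\eta}\big(r^{2-2\eta}\log(1/r)\big)^{2/3}\lesssim\Theta_1(z)\,r^{5/4}\,.
\]
This concludes the proof. \qed

\section{Structure in codimension one}\label{sec:codim}

We prove that $X$ has at least $n-1$ splitting directions outside a set that is negligible for \eqref{eq:local}.

\subsection{Content and rank}
Define
\[
\cC_s(A)=\inf\Big\{\sum_i\frac{\m(B_{r_i}(x_i))}{r_i}:A\subset\bigcup_iB_{r_i}(x_i),\ r_i\le s\Big\}\,,\qquad
\cc(A;x,s)=\frac{s\,\cC_s(A\cap B_s(x))}{\m(B_s(x))}\,.
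\]
Call $A$ \emph{null} if $\cC_1(A)=0$. By doubling, this does not depend on the upper bound for the radii. We use two standard covering facts.
\begin{itemize}
\item[(C1)] If $A$ is bounded and not null, then $\cc(A;x_i,s_i)\ge c$ for some $x_i\in A$ and $s_i\to0$. Otherwise, refining a nearly optimal cover would halve its cost.
\item[(C2)] If $A$ is Borel and $\sigma$ is a Radon measure, then $s\,\sigma(B_s(x)\setminus A)/\m(B_s(x))\to0$ for all $x\in A$ outside a null set.
\end{itemize}

For $g\in W^{1,2}$, let $\mathsf Mg(x)=\sup_{s\le1}s\fint_{B_s(x)}|\nabla g|^2$. By Vitali's lemma, $\cC_1(\{\mathsf Mg>a\})\lesssim\|\nabla g\|_2^2/a$. Where $\mathsf Mg$ is finite, the Poincar\'e inequality and telescoping give a value $g^*(x)$ with
\[
\fint_{B_s(x)}|g-g^*(x)|^2\lesssim s\,\mathsf Mg(x)\,.
\]
Restricting the supremum to $s\le r\le1$, the same argument gives
\begin{equation}\label{eq:trace}
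\cC_1\Big(\Big\{x\in E:\Big|g^*(x)-\fint_{B_r(x)}g\Big|\ge1\Big\}\Big)\lesssim r\int_{N_r(E)}|\nabla g|^2\,.
\end{equation}

Let $\cD$ be the space of compactly supported functions with bounded Laplacian. For $u\in\cD^j$, both $G_u$ and $J_u$ belong to $W^{1,2}$. Choose countable sets $\cU_j\subset\cD^j$ such that the functions $J_u$, $u\in\cU_j$, are $W^{1,2}$-dense in $\{J_u:u\in\cD^j\}$. Discard the null set where one of the countably many functions $\mathsf MG_u$ is infinite, and put
\[
S_k=S_k(X):=\{x:J_u^*(x)=0\text{ for all }u\in\cU_{k+1}\}\,,\qquad S_{-1}=\emptyset\,.
\]
By \eqref{eq:trace}, for every $u\in\cD^{k+1}$ we have $J_u^*=0$ on $S_k$ outside a null set. So, up to null sets, $S_k$ is independent of our choices and of scaling. Using cut-off coordinate functions, we also get, up to null sets,
\begin{equation}\label{eq:prod}
S_k(\R^k\times Z)\subset\R^k\times S_0(Z)\,,\qquad S_0(\R\times Z)=\emptyset\,,\qquad S_0([0,\infty))\subset\{0\}\,.
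\end{equation}

Call a compact set \emph{tame} if each $\mathsf MG_u$, $u\in\bigcup_j\cU_j$, is bounded on it. Any compact set becomes tame after the removal of an open set of arbitrarily small content. On a tame set, $G_u^*$ is continuous.

\begin{lemma}\label{lem:fibre}
Let $k<n$ and $u\in\cU_k$, and let $K$ be a tame set on which $G_u^*$ is invertible. Put $u_x=G_u^*(x)^{-1/2}(u-u(x))$. If $x_i\in K$ and $s_i\to0$, then every limit of $X_{x_i,s_i}$ has the form $\R^k\times Z$ with $Z$ noncompact, and $u_{x_i}/s_i$ converges to the projection.
\end{lemma}

For $k=0$, the map $u$ is understood to be absent.

\begin{proof}
The splitting follows from (F4). Define
\[
w(x,s)=s^{-1}\sup_{B_s(x)}\big(\dd_x^2-|u_x|^2\big)_+^{1/2}\,.
\]
In a limit space, this becomes the minimum of $1$ and the radius of $Z$ about its base point. Hence $w(x,s/2)=\min\{1,2w(x,s)\}+o(1)$ as $s\to0$, uniformly on $K$.

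Fix $x\in K$. If $w(x,2^{-i})\le1/2$ for all large $i$, then $w(x,2^{-i})\to0$, and all tangents at $x$ are $\R^k$. This gives $\m(B_s(x))=s^{k+o(1)}$, against Theorem~\ref{thm:sep}(ii).

So $w(x,2^{-i})>1/2$ for arbitrarily large $i$. This condition is open in $x$, and for large $i$ it persists when $i$ increases. By compactness, it holds on all of $K$ for all large $i$. Thus $Z$ has infinite radius.
\end{proof}

\begin{lemma}\label{lem:usc}
Let pointed $\RCD(-(N-1),N)$ spaces $X_i$ converge to $Y$. Suppose that the sets $F_i\subset S_k(X_i)$ lie in shrinking neighbourhoods of a compact set $F\subset Y$. Then
\[
\limsup_i\cC_1(F_i)\lesssim\cC_1(F\cap S_k(Y))\,.
\]
\end{lemma}

\begin{proof}
Choose open balls of total cost at most $\cC_1(F\cap S_k(Y))+\eps$, such that the uncovered part of $F$ is tame and misses $S_k(Y)$. There is a finite positive combination $g$ of functions $J_u$, $u\in\cU_{k+1}$, such that $\fint_{B_r(y)}g>2$ on that part for all small $r$. Fix such an $r$. Finitely many of the balls cover the points of $F$ where this inequality fails, and we transfer these balls to $X_i$.

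Using resolvents and cut-offs, approximate each of the maps $u$ strongly in $W^{1,2}$ by maps in $\cD(X_i)^{k+1}$ with uniformly bounded gradients and Laplacians. The corresponding functions $g_i$ converge to $g$ in $L^2$ and are bounded in $W^{1,2}$, independently of $r$.

For large $i$, on the part of $F_i$ not yet covered we have $\fint_{B_r}g_i>1$, while $g_i^*=0$ outside a null set. By \eqref{eq:trace}, this part has content $O(r)$. Let $r\to0$, and then $\eps\to0$.
\end{proof}

The next estimate is superlinear in the mass of the Laplacian.

\begin{lemma}\label{lem:super}
Let $s\le1/10$ and $\dd(p_i,x)\ge3$ for $i=1,\dots,j$. Assume that $\osc_{B_s(x)}\sum_ia_i\dd_{p_i}\ge\lambda s|a|$ for all $a\in\R^j$. Then
\[
\cc(S_{j-1};x,s)\le C(N,\lambda)\,b^{1+1/2N}\,,\qquad\text{where }b=\frac{s\sum_i\sigma_{p_i}(B_{10s}(x))}{\m(B_s(x))}\,.
\]
\end{lemma}

\begin{proof}
We may assume that $b$ is small. Work on $X_{x,s}$. Since $b\ge s$, its lower Ricci bound is $-Cb$. Let $f$ be one of the rescaled functions $f_{p_i}$, and let $t=b^{1/N}$.

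We have $|\Delta f|(B_{10})\lesssim b$. By \eqref{eq:sigma}, the Gaussian tails coming from outside $B_{10}$ are $O(e^{-c/t})=O(b)$. Hence
\[
\|\Delta P_tf\|_{L^1(B_5)}\lesssim b\,,\qquad\|P_tf-f\|_{L^1(B_5)}\lesssim tb\,.
\]
As $P_tf-f$ is $C$-Lipschitz, it follows that $\sup_{B_4}|P_tf-f|\lesssim(tb)^{1/(N+1)}=t$. For a cut-off $\chi$ between $B_3$ and $B_4$, integration by parts gives
\[
\int\chi(1-|\nabla P_tf|^2)=\int\chi\ip{\nabla(f-P_tf)}{\nabla(f+P_tf)}\lesssim tb\,.
\]
Use \eqref{eq:BE} with the curvature bound $-Cb$. We find that $\psi=\fint_{t/4}^{t/2}P_\tau f\di\tau$ satisfies $\int_{B_2}|\Hess\psi|^2\lesssim b$. Also $|\psi-f|\lesssim\sqrt t$.

Let $G$ be the Gram matrix of the $j$ functions $\psi$. The oscillation hypothesis, the Lipschitz bound and the Poincar\'e inequality imply $\bar G:=\fint_{B_2}G\ge c(N,\lambda)I$. Moreover,
\[
\int_{B_2}\big(|G-\bar G|^2+|\nabla G|^2\big)\lesssim b\,.
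\]
Put $r=b^{1/2N}$. The averages of $\det G$ on all balls $B_r(y)$, $y\in B_1$, are then at least $c(N,\lambda)$. On the other hand, $(\det G)^*=0$ on $S_{j-1}$ outside a null set. By \eqref{eq:trace}, $\cC_1(S_{j-1}\cap B_1)\le C(N,\lambda)rb$.
\end{proof}

\subsection{Points of rank zero}
\begin{proposition}\label{prop:zero}
Let $Z$ be a noncompact $\RCD(0,N)$ space. If $S_0(Z)$ is not null, then $Z$ is a half-line.
\end{proposition}

\begin{proof}
Choose $p$ such that $S=S_0(Z)\cap\{\dd_p>4\}$ is not null. Write $\sigma=\sigma_p$ and $b(x,s)=s\,\sigma(B_s(x))/\m(B_s(x))$. Lemma~\ref{lem:super} with $j=1$ gives, for $x\in S$ and small $s$,
\begin{equation}\label{eq:gap}
\cc(S;x,s)\lesssim b(x,10s)^{1+1/2N}\,.
\end{equation}

\textbf{Step 1: a density gap.} Since $\sigma\ge\m$, every point has arbitrarily small radii $s$ with $\sigma(B_{50s}(x))\lesssim\sigma(B_s(x))$. Apply Vitali's lemma to these balls and use \eqref{eq:gap}. This shows that the set of points of $S$ where $b(x,s)\to0$ is null.

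By \eqref{eq:sigma} and (C2), for $x\in S$ outside a null set,
\[
b(x,s)\lesssim\cc(S;x,s)+o(1)\lesssim b(x,10s)^{1+1/2N}+o(1)\,.
\]
So either $b(x,s)\to0$, or both $b(x,s)$ and $\cc(S;x,s)$ exceed a constant $c(N)$ for all small $s$. Hence there are $s_0>0$ and a closed set $\Sigma$, not null, on which both quantities exceed $c$ for all $s\le s_0$.

By Lemma~\ref{lem:usc} and \eqref{eq:prod}, no limit of spaces $Z_{x_i,s_i}$ with $x_i\in\Sigma$ and $s_i\to0$ splits off a line.

\textbf{Step 2: the first blow-up.} Choose $x\in\Sigma$ at which (C2) holds for $\Sigma$ and $\sigma$. Let $(W,w)$ be any tangent at $x$, and let $\varphi$ be a corresponding limit of $(\dd_p-\dd_p(x))/s$. The rescaled Laplacians have locally bounded mass, so the convergence is strong in $W^{1,2}_{\rm loc}$, and $|\nabla\varphi|=1$.

Moreover $\Delta\varphi=-\sigma_W$, where $\sigma_W\ge0$ is the limit of the rescalings of $\sigma$. Its support $T$ contains $w$ and consists of limits of points of $\Sigma$. Therefore $\sigma_W(B_r(y))\simeq\m(B_r(y))/r$ for all $y\in T$ and $r>0$. By Step~1, no tangent at a point of $T$ splits off a line. In particular $\m(T)=0$, and $T$ contains no interior point of a geodesic.

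On $W\setminus T$, Bochner's inequality gives $\Hess\varphi=0$. By (F5) and approximation, any two points of $W$ are joined by a geodesic along which $\varphi$ is affine.

\textbf{Step 3: the second blow-up.} Fix $q\in W$. At $\sigma_W$-a.e.\ point $y\ne q$, differentiation of measures gives a number $a\ge0$ with
\[
|\Delta\dd_q+a\sigma_W|(B_s(y))=o\big(\sigma_W(B_s(y))\big)\,.
\]
Blow up at $y$. The functions $\varphi$ and $\dd_q$ give limits $\varphi'$ and $\varphi''$, which vanish at the base point, have gradient of length one, and satisfy $\Delta\varphi''=a\Delta\varphi'$. As in Step~2, their Hessians vanish outside a closed negligible set.

The function $\varphi''-a\varphi'$ is harmonic on the whole tangent space, and its Hessian vanishes almost everywhere. So its gradient has constant length. Since the tangent space does not split, this length is zero. Hence $a=1$ and $\varphi''=\varphi'$.

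Take a geodesic from $y$ to $q$ along which $\varphi$ is affine. Since $\dd_q$ has slope $-1$ along it, so does $\varphi$. Thus $\varphi(q)=\varphi(y)-\dd(y,q)$. By continuity this holds for every $y\in T$. As $q$ was arbitrary, $\varphi=-\dd_w$ and $T=\{w\}$.

So $\dd_w$ is harmonic away from $w$, which means that $\m(B_r(w))$ is linear in $r$. This holds for every tangent at $x$, and hence $\m(B_s(x))=s^{1+o(1)}$. By Theorem~\ref{thm:sep}(ii), $Z$ has essential dimension one. We conclude by (F3) and \eqref{eq:prod}.
\end{proof}

\subsection{Points of higher rank}
\begin{proposition}\label{prop:rank}
The set $S_{n-2}$ is null.
\end{proposition}

\begin{proof}
Suppose not. Then, for some $k\le n-2$, there is a set $F\subset S_k$ that is not null and is contained in a set $K$ as in Lemma~\ref{lem:fibre}. By (C1), choose $x_i\in F$ and $s_i\to0$ with $\cc(F;x_i,s_i)\ge c$.

From now on we work in $X_i=X_{x_i,s_i}$, and write $u$ for $u_{x_i}/s_i$. By Lemmas~\ref{lem:fibre} and~\ref{lem:usc}, Proposition~\ref{prop:zero} and \eqref{eq:prod}, a subsequence converges to a weighted half-space $\R^k\times[0,\infty)$. Put $j=k+1$. We will show that $\cC_1(F\cap B_1(x_i))\to0$, which is a contradiction.

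\textbf{Step 1: separation in dimension $j$.} Fix $R$ so large that $\m(B_{10})<\m(B_R)/8$ in the limit. We claim that $B_R(x_i)$ is $(j,L)$-separating for large $i$, with $L$ independent of $i$.

On the half-space, choose $v\in\cD^j$ with $J_v=1$ on $B_{4R}$, except in a thin strip along the boundary. Approximate it by maps $v_i$ as in Lemma~\ref{lem:usc}, and let $\mathfrak n_i=(v_i)_\#(J_{v_i}\m)$. For $\zeta\in C^1_c(\R^j)$,
\[
\int\partial_a\zeta\di\mathfrak n_i=-\int\zeta(v_i)\diver\Big(\sum_b(\operatorname{adj}G_{v_i})_{ab}\nabla v_{i,b}\Big)\di\m\,.
\]
The divergence is bounded in $L^1$. So the $\mathfrak n_i$ have densities bounded in $BV(\R^j)$, and these densities are uniformly integrable.

Apply the maximal inequalities on $X_i$ and on $\R^j$. Outside a subset of $B_{2R}(x_i)$ of small measure, we have, for all $r\le R$,
\[
\fint_{B_r(y)}J_{v_i}\ge\frac12\,,\qquad\mathfrak n_i(B_r(v_i(y)))\le Mr^j\,,
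\]
with $M$ independent of $i$. The second bound extends to larger radii because the masses are bounded. Since the $v_i$ are uniformly Lipschitz, we get $\m(B_r(y))\le M'r^j$. Theorem~\ref{thm:sep}(i) now proves the claim.

\textbf{Step 2: a stopping radius.} Fix $\eps>0$. For $x\in F\cap B_1(x_i)$ and $s\in\{1,1/2,1/4,\dots\}$, call $B_s(x)$ \emph{heavy} if $\cC_s(S_k\cap B_s(x))>\eps s^k$. Let $\rho(x)$ be the largest such radius for which the ball is not heavy, and put $\rho(x)=0$ if there is none.

A heavy ball satisfies $\m(B_s(x))\ge\eps s^j$. By Step~1 and \eqref{eq:ahl}, it also satisfies $\cc(S_k;x,s)\gtrsim\eps/L$. As above, any limit of rescaled heavy balls, as $i\to\infty$, is the unit ball of a pointed weighted half-space, and its closure meets the boundary.

If $\rho(x)>0$, then either $\rho(x)=1$ or $B_{2\rho(x)}(x)$ is heavy. In both cases $(X_i)_{x,\rho(x)}$ is $o(1)$-close to a pointed weighted half-space, uniformly in $x$. Call $x$ a \emph{boundary point} if the base point of that half-space is within $1/100$ of the boundary, or if $\rho(x)=0$. Otherwise call $x$ an \emph{interior point}.

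\textbf{Step 3: boundary points.} Let $x\ne y$ be boundary points with $d=\dd(x,y)\ge\frac15\max\{\rho(x),\rho(y)\}$. In any limit at scale $d$, as $i\to\infty$, both points lie within $1/20$ of the boundary. For $x$, this follows from the definition if $\rho(x)/d$ stays away from $0$. If $\rho(x)/d\to0$, it follows because all smaller balls of comparable radius are heavy. The same applies to $y$. Hence, for large $i$,
\[
|u(x)-u(y)|\ge d/2\,.
\]
In particular, $u$ is bi-Lipschitz on $\{\rho=0\}$. This set is covered by $O(s^{-k})$ balls of radius $s$, each of measure $O(s^n)$. It is null because $k\le n-2$.

Cover the other boundary points by balls $B_{\rho_a}(x_a)$, where $\rho_a=\rho(x_a)$, whose fifths are disjoint. The Euclidean balls $B_{\rho_a/20}(u(x_a))$ are disjoint, so $\sum_a\rho_a^k\lesssim1$. None of the balls $B_{\rho_a}(x_a)$ is heavy. Thus the boundary points have content at most $C\eps$.

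\textbf{Step 4: interior points.} Cover them by balls $B_{r_a}(x_a)$, where $r_a=10^{-4}\rho(x_a)$, whose fifths are disjoint.

The balls $B_{10r_a}(x_a)$ have bounded overlap for large $i$. Indeed, suppose that two of them meet and that $r_b\le10^{-4}r_a$. Then $x_b$ is the centre of a heavy ball of radius between $5r_a$ and $10r_a$. This ball stays away from the boundary of the half-space at $x_a$, which contradicts Step~2. So balls that meet have comparable radii.

By Lemma~\ref{lem:usc} and \eqref{eq:prod}, $\cc(S_k;x_a,r_a)=o(1)$, uniformly in $a$. Also $\m(B_{r_a}(x_a))\ge c(\eps)r_a^j$, with a constant independent of $i$ and $a$. Put $\bar\sigma=\int\sigma_p\di\nu(p)$. Apply Lemma~\ref{lem:pivot} with $\psi_p=\dd_p$ and
\[
Y=\big\{p\notin B_{10}(x_i):\sigma_p(B_{10r_a}(x_a))\le4\bar\sigma(B_{10r_a}(x_a))\big\}\,.
\]
Lemma~\ref{lem:super} then gives
\[
\cc(S_k;x_a,r_a)\le C(\eps,L)\,b_a^{1+1/2N}\,,\qquad b_a=\frac{r_a\,\bar\sigma(B_{10r_a}(x_a))}{\m(B_{r_a}(x_a))}\,.
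\]
The two estimates together imply $\cc(S_k;x_a,r_a)\le o(1)\,b_a$. Summing over $a$, the interior points have content at most $o(1)\,\bar\sigma(B_2(x_i))=o(1)$.

We have shown that $\limsup_i\cC_1(F\cap B_1(x_i))\le C\eps$ for every $\eps>0$.
\end{proof}

\section{Identification of the boundary measure}

We now prove Theorem~\ref{thm:limit}. Fix a closed ball $\mathbf B\subset X$. In this section, constants may depend on $X$ and $\mathbf B$. By Theorem~\ref{thm:sep}(ii) and \eqref{eq:local}, near $\mathbf B$ we have
\begin{equation}\label{eq:loc2}
\Theta_s\le C\,,\qquad|\mu_r|(B_s(x))\le C\,\frac{\m(B_s(x))}s\qquad\text{for all }r,s\le1\,.
\end{equation}

Given $\eps>0$, Proposition~\ref{prop:rank} provides a tame set $K\subset\mathbf B\setminus S_{n-2}$ with $\cC_1(\mathbf B\setminus K)<\eps$. Then $|\mu_r|(\mathbf B\setminus K)\le C\eps$ for all $r\le1$. The set $K$ is a finite union of compact sets $K^a$, on each of which some $u^a\in\cU_{n-1}$ has invertible Gram matrix. By Lemma~\ref{lem:fibre} and (F3), all limits of $X_{x,s}$, for $x\in K$ and $s\to0$, are $\R^n$ or weighted half-spaces. We call these limits \emph{models}.

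\subsection{The boundary part of $K$}
Take $\delta\le\delta(N)$ so small that the base point of a $\delta$-regular model is at distance at least $1$ from its boundary. On such a model, the logarithmic derivative of the weight is bounded on the ball of radius $1/2$. So there is $\eta>0$ such that the model is $\delta/2$-regular at all scales up to $\eta$.

By compactness, there is $s_0>0$ such that, for $x\in K$ and $s\le s_0$, regularity at scale $s$ implies regularity at all scales in $[\eta^2s,\eta s]$. By induction, it implies regularity at all scales up to $\eta s$. Define
\[
K_\ell=K\cap\bigcap_{\ell\le s\le s_0}\Bad_{\delta,s}\,,\qquad K_0=\bigcap_{\ell>0}K_\ell\,.
\]
These sets are compact. We have $K\cap\Bad_{\delta,\ell}\subset K_{\ell/\eta}$ for small $\ell$, and $K\cap\partial^*X\subset K_0$.

If $x_i\in K_{\ell_i}$, $s_i\to0$ and $\ell_i/s_i\to0$, then the base point of any limit of $X_{x_i,s_i}$ lies on the boundary. After subdividing the sets $K^a$, we therefore find $A\ge1$ and $c_K>0$ such that, for small $\ell$,
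\begin{equation}\label{eq:bilip}
|u^a(x)-u^a(y)|\ge c_K\,\dd(x,y)\qquad\text{if }x,y\in K^a\cap K_{\ell/\eta}\text{ and }\dd(x,y)\ge A\ell\,.
\end{equation}
Thus $K_0$ is rectifiable, and $\beta=\haus^{n-1}\res K_0$ is finite. For the same reason, $u^a_x$ is $(1+o(1))$-bi-Lipschitz on small neighbourhoods of $x$ in $K_0\cap K^a$. Consequently, at $\beta$-a.e.\ $x$, the blow-ups of $K_0$ and $\beta$ are the boundary hyperplane of the model and its Lebesgue measure.

\begin{lemma}\label{lem:trace}
At $\beta$-a.e.\ $x$, either $x\in\partial^*X$ or $\Theta_s(x)\to0$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
Work in the interior of an $(n,L)$-separating ball. By Rademacher's theorem, differentiation of measures and Fubini's theorem, for $\beta$-a.e.\ $x$ the following holds for $\nu$-a.e.\ $p$. In the chart $u^a_x$, the restriction of $\dd_p$ to $K_0$ is differentiable at $x$, with some gradient $\mathbf a_p\in\R^{n-1}$. Moreover, there is a number $c_p$ with
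\[
|\Delta\dd_p+c_p\beta|(B_s(x))=o(s^{n-1})\,.
\]

Suppose that $\Theta_{s_i}(x)$ has a positive limit for some sequence $s_i\to0$. Along a subsequence, $(X,\dd/s_i,\m/s_i^n,x)$ converges to $\R^n_+$ with a measure $h(\xi_n)\Leb^n$. Any blow-up $\varphi_p$ of $\dd_p$ is $1$-Lipschitz and equals $\mathbf a_p\cdot\xi'$ on the boundary, where $\xi=(\xi',\xi_n)$.

If $|\mathbf a_p|=1$, this forces $\varphi_p=\mathbf a_p\cdot\xi'$ everywhere. Suppose that this happened for $\nu$-a.e.\ $p$. By Egorov's theorem there would be a set $Y$, with $\nu(Y)\ge1/2$, on which the convergence is uniform. The blow-ups would span only $n-1$ dimensions, contradicting Lemma~\ref{lem:pivot}. So we can fix $p$ with $|\mathbf a_p|<1$, and use this same $p$ for all sequences $s_i$.

We have $|\nabla\varphi_p|=1$, and $\Delta\varphi_p$ equals $-c_p\haus^{n-1}$ restricted to the boundary. By Bochner's inequality, $\varphi_p$ is affine. Thus $\varphi_p=\mathbf a_p\cdot\xi'+b\,\xi_n$ with $b^2=1-|\mathbf a_p|^2>0$. Harmonicity in the interior shows that $h$ is constant. The boundary term then gives
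\[
h=\frac{|c_p|}{\sqrt{1-|\mathbf a_p|^2}}\,.
\]
Hence $\Theta_s(x)$ has only one positive limit point as $s\downarrow0$, namely $h/2$. The set of limit points is connected, because $\Theta_s(x)$ is continuous in $s$. So $\Theta_s(x)\to h/2$, and $x\in\partial^*X$ with $\theta(x)=h$.
\end{proof}

We put $\theta=0$ on $K_0\setminus\partial^*X$. Given $\eps'>0$, choose a compact set $K'\subset K_0$ with $\beta(K_0\setminus K')<\eps'$, such that $\beta(B_s(x))\ge cs^{n-1}$ for all $x\in K'$ and all sufficiently small $s$, uniformly in $x$. For $R\ge A$, let $T_r=N_{Rr}(K')$.

\subsection{The mass away from $K'$}
We claim that
\begin{equation}\label{eq:away}
\limsup_{r\downarrow0}|\mu_r|(K\setminus T_r)\le C_K\big(\eps'+R^{-1/4}\big)\,.
\end{equation}
Let $\ell\le Rr/A$, and take a maximal $A\ell$-separated subset of $(K^a\setminus T_r)\cap\Bad_{\delta,\ell}$. By \eqref{eq:bilip}, the images of its points under $u^a$ are at distance at least $c_K\ell$ from each other and from $u^a(K'\cap K^a)$. As $\ell\to0$, they lie in shrinking neighbourhoods of the compact set $u^a(K_0\cap K^a)$. So there are at most $C_K(\eps'+o(1))\ell^{1-n}$ of them.

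We apply \eqref{eq:sum} to $K\setminus T_r$, on a fixed finite cover by small balls. By \eqref{eq:loc2}, the integrals in \eqref{eq:sum} with $\ell\le Rr/A$ are at most $C_K(\eps'+o(1))\ell$. The remaining ones are at most $C\ell$ by Theorem~\ref{thm:sing}. Summation gives \eqref{eq:away}.

\subsection{The mass near $K'$}
Let $\phi$ be continuous and compactly supported in the interior of $\mathbf B$. By Fubini's theorem,
\begin{equation}\label{eq:fub}
\int_{T_r}\phi\di\mu_r=\int\bigg(\int_{T_r\cap B_{2Rr}(x)}\frac{\phi(y)}{\beta(B_{2Rr}(y))}\di\mu_r(y)\bigg)\di\beta(x)\,.
\end{equation}
The inner integral is bounded, by \eqref{eq:loc2} and the choice of $K'$. It vanishes for small $r$ if $x\notin K'$. It tends to zero if $\Theta_r(x)\to0$, again by \eqref{eq:loc2}.

By Lemma~\ref{lem:trace}, it remains to consider a point $x\in\partial^*X$ at which $K'$ and $\beta$ blow up to the boundary hyperplane and its Lebesgue measure. For fixed $\tau>0$, the rescaled functions $\Theta_{\tau r}$ converge locally uniformly to their counterparts on the half-space. Also, \eqref{eq:loc2} gives
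\[
\fint_{B_{2Rr}(x)}|\theta-\Theta_{\tau r}|\di\m\le C\tau\,.
\]
Letting $r\to0$ and then $\tau\to0$, we see that the rescaled density converges in $L^1$ to the constant $\theta(x)$. Therefore both $r^{1-n}\mu_r$ and $r^{1-n}|\mu_r|$ converge, after rescaling, to
\[
\theta(x)^2\,\frac{\Leb^n(B_1(\xi)\setminus\R^n_+)}{\omega_n}\di\xi\qquad\text{on }\R^n_+\,.
\]
In the limit, the denominator in \eqref{eq:fub} is the measure of the horizontal slice of $B_{2R}(0)$ through $\xi$. So the inner integral tends to $\gamma_n\theta(x)^2\phi(x)$. By dominated convergence,
\[
\lim_{r\downarrow0}\int_{T_r}\phi\di\mu_r=\lim_{r\downarrow0}\int_{T_r}\phi\di|\mu_r|=\gamma_n\int_{K'}\phi\,\theta^2\di\haus^{n-1}\,.
\]

\subsection{Proof of Theorem~\ref{thm:limit}}
Combine the last formula with \eqref{eq:away}, and let $R\to\infty$ and $\eps'\to0$. We obtain
\[
\limsup_{r\downarrow0}\Big|\int\phi\di\mu_r-\gamma_n\int_{K\cap\partial^*X}\phi\,\theta^2\di\haus^{n-1}\Big|\le C\eps\|\phi\|_\infty\,,
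\]
with $C$ independent of $K$. The same estimate holds for $|\mu_r|$.

Now let $K$ increase along a sequence with $\eps\to0$. The part of $\mathbf B$ that is never covered is null. Null subsets of $\partial^*X$ are $\haus^{n-1}$-negligible, because $\Theta_s$ has a positive limit at each point of $\partial^*X$. Hence $\partial^*X\cap\mathbf B$ is countably $\haus^{n-1}$-rectifiable. By Theorem~\ref{thm:bound} and monotone convergence, the measure $\theta^2\haus^{n-1}\res\partial^*X$ is locally finite, and the asserted weak convergence follows. \qed

\end{document}
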